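# Linearity Testing with Three Queries on a Domain of Polynomial Size

Claude

*Autonomous unpublished manuscript*

## Abstract

The linearity test of Blum, Luby and Rubinfeld reads three uniformly distributed bits of a word, and rejects with probability at least the distance of the word from the Hadamard code. This holds all the way to distance $1/2$, so any advantage over a random word certifies correlation with a codeword. The Hadamard code, however, has exponential length.

We show that polynomial length suffices. For every $\varepsilon>0$ we construct binary linear codes of dimension $n$, length $n^{\mathrm{poly}(1/\varepsilon)}$ and relative distance $1/2-\varepsilon$, together with a test that checks the parity of three uniformly distributed coordinates. The test rejects every word with probability at least $1-\varepsilon$ times its distance from the code. To our knowledge, no such code of length $2^{o(n)}$ was known.

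The main step is a low soundness agreement theorem for functions that are affine along a sparse set of directions. We impose a cyclic symmetry whose order has no small prime factor, and show that it forces local lists of affine functions to come from global codewords.

## 1 Introduction

Linearity testing is a basic tool in property testing, coding theory and probabilistically checkable proofs. A message $z\in\mathbb F_2^n$ is encoded by the values of some linear forms, and one wants to estimate, from very few queries, how far a given word is from a valid encoding. The Hadamard code uses all $2^n$ forms. This paper asks how many of them are needed.

### 1.1 Linearity Testing with 3 Queries

The test of Blum, Luby and Rubinfeld [BLR93] samples $u,u'\in\mathbb F_2^n$ and checks that $f(u)+f(u')+f(u+u')=0$. It has a natural analog for any linear code.

**Definition 1.1.** A *BLR tester* for a linear code $\mathcal C\subseteq\mathbb F_2^\Omega$ is a distribution over triples $(i_1,i_2,i_3)\in\Omega^3$ such that:

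1. It is invariant under permuting the triple, and each query is uniform in $\Omega$.
2. Every $c\in\mathcal C$ satisfies $c(i_1)+c(i_2)+c(i_3)=0$ with probability $1$.

We write $\mathrm{rej}(f)$ for the probability that a word $f$ violates this equation.

For the Hadamard code, Bellare, Coppersmith, Håstad, Kiwi and Sudan [BCHKS96] proved that $\mathrm{rej}(f)\ge\mathrm{dist}(f,\mathcal C)$, where $\mathrm{dist}$ is relative Hamming distance. In the *99% regime* this says that a word that is rarely rejected is close to a codeword. In the *1% regime* it says that a word accepted with probability $1/2+\delta$ agrees with a codeword on a $1/2+\delta$ fraction of the coordinates. The constant $1$ cannot be improved for codes of vanishing rate, since a random word has both distance and rejection probability close to $1/2$.

### 1.2 Size Efficient Linearity Testing

In the 99% regime very short codes are known [GS06], including locally testable codes of constant rate and distance [DELLM22, PK22]. These results bound the rejection probability by a small constant times the distance, and so say nothing about a word that passes with probability $0.51$. We consider the following question.

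> **Is there a code of polynomial length with a BLR tester that is as sound as the tester of the Hadamard code?**

#### 1.2.1 Results in the Low Soundness Regime

The randomness of the BLR test can be reduced [BSVW03], but this does not shorten the code. Kopparty and Saraf [KS10] test random linear codes of length $2^{\Omega(n)}$ in the 1% regime. Samorodnitsky [Sam07] treats the quadratic Reed–Muller code, which has length $2^{O(\sqrt n)}$, using eight queries.

Another line of work restricts the Hadamard code to vectors of a given weight [DDGKS17]. On the middle slice, the 1% regime was handled with four queries by Kalai, Lifshitz, Minzer and Ziegler [KLMZ24], and with three by Larsen, Mittal, Richelson and Roy [LMRR26]. That domain is still exponential. Sparse vectors behave differently: Khot and Mittal [KM25] show that the natural tests on the $p$-biased cube need at least $1+1/p$ queries in the 1% regime.

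The uniformity requirement in Definition 1.1 matters. Without it, a tester may spend its queries on an auxiliary proof that occupies a negligible part of the word. Composition methods as in [Hås01, MR10] then become available, but they certify no correlation on the auxiliary part. Even with a proof, Ben-Sasson, Harsha, Lachish and Matsliah [BHLM09] show that for some codes, optimal three-query soundness forces the proof to be exponentially long.

#### 1.2.2 Abelian Cayley Complexes

The parity checks of a BLR tester are the triangles of a Cayley complex over $\mathbb F_2^n$. Sparse complexes of this kind with arbitrarily good local spectral expansion were constructed by Golowich [Gol23], with $2^{O(\sqrt n)}$ generators, and by Dikstein, Liu and Wigderson [DLW25], with $2^{n^\varepsilon}$ generators.

The work closest to ours is that of Mao [Mao26], who obtained $\mathrm{poly}(n)$ generators using functions that are affine along a small-bias set of directions. We use this class of functions, and Mao's way of turning them into binary words with checks of weight three. Mao's theorems concern spectral expansion. For direct product tests, spectral expansion alone does not give soundness in the 1% regime [BM24, DD24], and most of our work goes into the corresponding obstructions here.

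### 1.3 Main Results

We answer the question positively, up to a factor $1-\varepsilon$ in the soundness.

**Theorem 1.2.** For every $\varepsilon>0$ there is an infinite family of binary linear codes $\mathcal C$, of dimension $n$ and length $n^{\mathrm{poly}(1/\varepsilon)}$, each with a BLR tester, such that:

1. **Distance:** every nonzero codeword has relative weight in $[1/2-\varepsilon,1/2+\varepsilon]$.
2. **Soundness:** every word $f$ satisfies $\mathrm{rej}(f)\ge(1-\varepsilon)\,\mathrm{dist}(f,\mathcal C)$.

For fixed $\varepsilon$, the code and the tester can be constructed in deterministic polynomial time.

The tester first chooses a constant-size *local view*, on which codewords restrict to linear functions, and then runs the usual test there. Theorem 5.1 shows that in almost every view, the large Fourier coefficients of $f$ are its correlations with a short list of global codewords. Other linearity tests therefore transfer too, such as the graph test of Samorodnitsky and Trevisan [ST00].

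**Corollary 1.3.** For all $t\in\mathbb N$ and $\varepsilon>0$ there are codes as in Theorem 1.2, of length $n^{\mathrm{poly}(t/\varepsilon)}$, with a tester that makes $t+\binom t2$ queries, always accepts codewords, and accepts any $f$ with probability at most
$$2^{-\binom t2}+\max_{c\in\mathcal C}\,|1-2\,\mathrm{dist}(f,c)|+\varepsilon .$$

We do not know whether the exponent in the length can be made independent of $\varepsilon$.

### 1.4 Proof Overview

We fix a large finite field $\mathbb F$, a space $V\cong\mathbb F^m$, and $m$ subspaces of constant dimension, whose cosets we call *flats*. A cyclic $p$-group $G$, with $p$ a large prime, acts on $V$ and permutes these subspaces transitively. Messages are the $G$-invariant functions $V\to\mathbb F$ that are affine on every flat.

Fourier analysis turns a word into short lists of values at the points of $V$. We must show that an affine function on a typical flat that meets 1% of these lists extends to a message. We use the two-step scheme of Bafna and Minzer [BM24] and Dikstein and Dinur [DD24], which passes through the list agreement problem of Gotlib and Kaufman [GK23]. As in [BM24], the lists are defined by a random threshold.

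#### 1.4.1 Reduction from 1% Agreement to 99% List Agreement

**Localizing to a square:** Two subspaces span a square, in which crossing affine functions glue into bi-affine functions. We show that a bi-affine function has nearly the same agreement on almost all of its columns. Otherwise, expansion would produce a popular Fourier character, and the scalars in $G$ would produce too many equally popular ones.

**Spreading to all directions:** To a point and a value we attach the set of directions in which that value extends. By the previous step this set barely changes along a flat, so by expansion it is popular. All of its cyclic shifts are equally popular, which forces it to be almost empty or almost full.

#### 1.4.2 List Agreement Testing Using Symmetry

**Correcting the lists:** The elementary symmetric functions of the lists pass a low degree test with probability close to $1$. We correct them to obtain a polynomial $P(x,Y)$ whose roots in $Y$ are the lists.

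**Concluding the global structure:** The polynomial $P$ factors into linear terms on a covering space of $V$. The deck transformations might permute the factors. However, they are products of symmetries of $P$ of $p$-power order, and there are fewer than $p$ factors. Each factor therefore descends to $V$.

## 2 Preliminaries

**Notation:** We write $\mu(S)$ for the density of a subset $S$ of a finite set. Throughout, $\mathbb F=\mathbb F_q$ has characteristic $2$, and $\mathrm{Tr}\colon\mathbb F\to\mathbb F_2$ is the trace. The additive characters of an $\mathbb F$-vector space are the functions $(-1)^{\mathrm{Tr}\,\chi(x)}$ with $\chi$ an $\mathbb F$-linear functional. "Affine" always means affine over $\mathbb F$. A function of two vector variables is *bi-affine* if it is affine in each. Distinct affine functions agree on at most a $1/q$ fraction of the points, and distinct bi-affine functions on at most a $2/q$ fraction.

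### 2.1 Properties of Expanders

The following is the expander mixing lemma, applied in each coordinate.

**Fact 2.1.** Let $(x,x')$ be a step of a symmetric random walk on a finite set, with $x$ uniform. Suppose that all nontrivial eigenvalues are at most $\lambda$, where $\lambda\ge0$. Then every function $w$ with values in a Euclidean space satisfies
$$\mathbb E\langle w(x),w(x')\rangle\le\|\mathbb E w\|^2+\lambda\,\mathbb E\|w\|^2 .$$

### 2.2 List Size Bounds

**Claim 2.2.** Suppose each point $x$ of a finite set has a list $\Lambda(x)$ of at most $L$ values. Let $\varphi_1,\dots,\varphi_k$ pairwise agree on at most a $2/q$ fraction of the points, and satisfy $\Pr_x[\varphi_i(x)\in\Lambda(x)]\ge\alpha$. If $\alpha^2\ge4L/q$, then $k\le2L/\alpha^2$.

*Proof.* Let $N(x,b)=|\{i:\varphi_i(x)=b\}|$. By Cauchy–Schwarz,
$$(k\alpha)^2\le L\cdot\mathbb E_x\sum_bN(x,b)^2\le L(k+2k^2/q).$$
Rearranging gives the claim. ∎

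## 3 The Construction

### 3.1 Parameters and Flats

Let $C$ be a large absolute constant and $L$ a sufficiently large integer. Set
$$\lambda=L^{-C},\qquad s=\lceil3/\lambda\rceil,\qquad p\in[s^2,2s^2]\text{ a prime},\qquad q=2^{p-1}.$$
We call a quantity *negligible* if it is at most $L^{O(1)}\lambda^{\Omega(1)}$, with absolute implied constants that do not depend on $C$. We choose $C$ so that each of the finitely many negligible quantities below is at most $L^{-100}$.

The prime $p$ divides $q-1$. Let $\omega$ generate the Sylow $p$-subgroup of $\mathbb F^*$, and let $r\ge p$ be its order. The family is indexed by large powers $m$ of $p$, and $o(1)$ refers to $m\to\infty$.

The binomial $X^m-\omega$ is irreducible over $\mathbb F$, because the only prime dividing $m$ is odd, divides $r$, and does not divide $(q-1)/r$ [LN97, Theorem 3.75]. Hence
$$V=\mathbb F[X]/(X^m-\omega)$$
is a field. Let $\zeta$ be the class of $X$. Then $\zeta^m=\omega$, and $G=\langle\zeta\rangle$ is a $p$-group of order $mr$. For an $\mathbb F$-subspace $A\subseteq V$, the subspace $A_j=\zeta^jA$ depends only on $j\in\mathbb Z_m$.

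**Lemma 3.1.** There is an $s$-dimensional subspace $A$ such that every nonzero linear functional on $V$ vanishes on $A_j$ for at most $\lambda m$ values of $j$.

*Proof.* This is the usual counting argument for quasi-cyclic codes. Choose $a_1,\dots,a_s\in V$ at random. For a fixed functional $\chi\ne0$, the map $a\mapsto(\chi(\zeta^ja))_{0\le j<m}$ is a bijection from $V$ to $\mathbb F^m$, since the vectors $\zeta^ja$ span $V$ whenever $a\neq0$. So $\chi$ violates the conclusion with probability at most $2^mq^{-s\lambda m}\le q^{-2m}$. Take a union bound over $\chi$, and note that the $a_i$ are linearly independent with probability $1-o(1)$. ∎

Fix such an $A$. Note that the subspaces $A_j$ span $V$. A *$j$-flat* is a coset of $A_j$, and a random flat is a random $j$-flat for a random $j$.

Consider the walk that moves from $x$ to $x+a$, for a random $j$ and a random $a\in A_j$. Its eigenvalue at $\chi$ is $\Pr_j[\chi|_{A_j}=0]$, so Fact 2.1 applies to it. Conditioning on $a\ne0$ only decreases the eigenvalues, so it applies to that walk as well.

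Let $\mathcal P_t$ be the space of functions $V\to\mathbb F$ that have degree at most $t$ on every line contained in a flat.

**Claim 3.2.** A nonzero $h\in\mathcal P_t$ has support of density at least $1-t/(q-1)-\lambda$.

*Proof.* A nonzero step from a point of the support $S$ stays in $S$ with probability at least $1-t/(q-1)$. By Fact 2.1, the average of this probability over $S$ is at most $\mu(S)+\lambda$. ∎

### 3.2 The Code and the Tester

Define
$$\mathcal A=\{y\colon V\to\mathbb F\ :\ y\text{ is affine on every flat, and }y(\zeta x)=y(x)\text{ for all }x\}.$$
The coordinate set is $\Omega=(V^*/G)\times\mathbb F^*$, where $V^*=V\setminus\{0\}$. The code $\mathcal C$ consists of the words
$$c_y(x,e)=\mathrm{Tr}(e\cdot y(x)),\qquad y\in\mathcal A .$$
Since $G$ acts freely on $V^*$, we may identify words with $G$-invariant functions on $V^*\times\mathbb F^*$ without changing relative distances.

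For each $j$, partition $V^*$ into *cells*: the $j$-flats other than $A_j$, and the singletons in $A_j\setminus\{0\}$. A random cell is the one containing a random point of $V^*$, for a random $j$. Its distribution is $o(1)$-close to that of a random flat.

Write a cell as $W=w+A'$, where $A'$ is $A_j$ or $\{0\}$, and put $U=\mathbb F\oplus A'$. A vector $(e,v)\in U$ with $e\ne0$ *addresses* the coordinate $(w+v/e,\,e)$. To an affine function $\varphi$ on $W$, with linear part $\varphi'$, associate the $\mathbb F_2$-linear function
$$(e,v)\mapsto\mathrm{Tr}\big(e\varphi(w)+\varphi'(v)\big).\tag{1}$$
This is a bijection between affine functions on $W$ and $\mathbb F_2$-linear functions on $U$. For $\varphi=y|_W$, the value (1) is the bit of $c_y$ addressed by $(e,v)$.

> **The tester.**
> 1. Sample a random cell.
> 2. Sample $u,u'\in U$, conditioned on $u$, $u'$ and $u+u'$ having nonzero first coordinates.
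> 3. Accept if the three addressed bits sum to zero.

By (1), codewords always pass. The three queries are exchangeable, and each is uniform in $W\times\mathbb F^*$, hence uniform in $\Omega$. So this is a BLR tester.

### 3.3 The Dimension of the Code

**Lemma 3.3.** For large $m$ we have $\dim_{\mathbb F}\mathcal A\ge2^{\gamma m}/(2mr)$, where $\gamma=(8s^2)^{-2}$.

*Proof.* We extend scalars to a copy $K$ of the field $V$. On $V\otimes_{\mathbb F}K$, multiplication by $\zeta$ has the $m$ distinct eigenvalues $\theta_i=\zeta^{1+ri}$, each of which generates $G$. Choose coordinates $u_1,\dots,u_m$ with $u_i(\zeta x)=\theta_iu_i(x)$.

Let $\mathcal B$ be the space of polynomials $y$ over $K$ such that, for every $j$, the polynomial $y(x+a)$ has degree at most $1$ in $a\in A_j\otimes K$. It is closed under $G$ and under partial derivatives.

The subspace $\mathcal B^G$ of invariants is cut out by linear equations over $\mathbb F$, so it has a basis defined over $\mathbb F$. Its elements are multilinear with respect to a basis of $V$ taken from $\bigcup_jA_j$. Those defined over $\mathbb F$ are therefore determined by their values on $V$. Thus $\dim_{\mathbb F}\mathcal A\ge\dim_K\mathcal B^G$.

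**Finding an element of large degree:** We use a Hilbert series estimate of Golod–Shafarevich type. Let $\mathcal M$ be the space of multilinear polynomials in $u_1,\dots,u_m$. The algebra $R=K[\partial_1,\dots,\partial_m]/(\partial_i^2)$ acts on $\mathcal M$, and $(D,y)\mapsto(Dy)(0)$ is a perfect pairing. For $y\in\mathcal M$,
$$y(x+a)=\prod_i\big(1+u_i(a)\partial_i\big)\,y(x).$$
Expand the product in the $s$ coordinates of $a\in A_j\otimes K$. There are at most $s^d$ monomials of degree $d$, and the coefficient of each is a homogeneous element of $R$ of degree $d$. Let $J$ be the ideal generated by these coefficients, over all $j$ and all $d\ge2$. Then $\mathcal M\cap\mathcal B$ is the annihilator of $J$, so its dimension is $\dim R/J$.

Evaluate Hilbert series at $\tau=1/(8s^2)$. Passing to the quotient by one homogeneous element of degree $d$ multiplies this value by at least $1-\tau^d$. Hence
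$$\dim R/J\ge(1+\tau)^m\prod_{d\ge2}(1-\tau^d)^{ms^d}\ge\big((1+\tau)(1-2s^2\tau^2)\big)^m\ge(1+\tau/2)^m .$$
This exceeds the number of multilinear monomials of degree less than $\tau^2m=\gamma m$. So some $y\in\mathcal M\cap\mathcal B$ has degree at least $\gamma m$. As $G$ acts diagonally on $\mathcal M$ and preserves $\mathcal M\cap\mathcal B$, we may take $y$ to be an eigenvector.

**Finding many invariants:** Let $\prod_{i\in S}u_i$ be the leading monomial of $y$ in the graded lexicographic order, so that $|S|\ge\gamma m$. For $B\subseteq S$, the polynomial $\big(\prod_{i\in S\setminus B}\partial_i\big)y\in\mathcal B$ has leading monomial $\prod_{i\in B}u_i$, and is an eigenvector with eigenvalue $\prod_{i\in B}\theta_i$. These polynomials are linearly independent. The number of invariant ones is
$$\frac1{mr}\sum_{\psi\in\widehat G}\ \prod_{i\in S}\big(1+\psi(\theta_i)\big).$$
The trivial character contributes $2^{|S|}$ to the sum.

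Let $\psi$ be nontrivial and put $\beta=\gamma/(4r)$. We have $\psi(\theta_i)\ne1$ for all $i$. At most $2\beta mr=\gamma m/2$ elements $g\in G$ satisfy $0<|\arg\psi(g)|\le2\pi\beta$. So the term of $\psi$ has modulus at most $2^{|S|}\cos(\pi\beta)^{\gamma m/2}$. For large $m$, these terms total at most $2^{|S|}/2$. ∎

## 4 The Agreement Theorem

We identify a set $\Lambda\subseteq V\times\mathbb F$ with the lists $\Lambda(x)=\{b:(x,b)\in\Lambda\}$, and call it *invariant* if $\Lambda(\zeta x)=\Lambda(x)$ for all $x$. For a function $\varphi$ on a flat $W$, write
$$\mathrm{agr}(\varphi)=\Pr_{x\in W}[\varphi(x)\in\Lambda(x)].$$

**Theorem 4.1.** Let $\Lambda$ be invariant, with $|\Lambda(x)|\le L$ for all $x$. Then there are $y_1,\dots,y_k\in\mathcal A$, with $0\le k\le8L^3$, such that the following holds for all but a negligible fraction of flats $W$. The restrictions $y_i|_W$ are distinct, and they include every affine $\varphi$ on $W$ with $\mathrm{agr}(\varphi)\ge1/L$.

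### 4.1 High Level Structure of the Proof

Put $\ell=8L^3$. Suppose that each flat $W$ has a list $\mathcal L(W)$ of at most $\ell$ affine functions. We say that the lists are *$\xi$-consistent* if there is an invariant $R\subseteq V\times\mathbb F$ such that, for every $j$,
$$\Pr_x\big[\varphi\mapsto\varphi(x)\text{ is a bijection from }\mathcal L(x+A_j)\text{ to }R(x)\big]\ge1-\xi .$$

Theorem 4.1 follows by combining the next two lemmas.

**Lemma 4.2.** In the setting of Theorem 4.1, there is $\theta\in[\frac1{2L},\frac1L]$ such that the lists $\mathcal L(W)=\{\varphi\text{ affine}:\mathrm{agr}(\varphi)\ge\theta\}$ have size at most $\ell$ and are $\xi$-consistent for a negligible $\xi$.

**Lemma 4.3.** If the lists $\mathcal L(W)$ are $\xi$-consistent with $\xi\le L^{-100}$, then there are $y_1,\dots,y_k\in\mathcal A$, with $k\le\ell$, such that for all but an $O(\ell^2\xi+\lambda)$ fraction of flats, $\mathcal L(W)$ consists of the $k$ distinct functions $y_i|_W$.

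### 4.2 Auxiliary Claims

The first claim is an axis-parallel test. Its use of bicliques follows Chiesa, Manohar and Shinkar [CMS20]. We need a conclusion that does not deteriorate with $s$.

View $A_i\times A_j$ as a grid with rows $a\in A_i$ and columns $a'\in A_j$. Suppose that every row and every column has a list of at most $\ell$ affine functions. A *crossing* is a tuple $(a,a',\varphi,\psi)$ in which $\varphi$ is listed on row $a$, $\psi$ is listed on column $a'$, and $\varphi(a')=\psi(a)$. The *mass* of a set of crossings is its size divided by $q^{2s}$.

A bi-affine $\Phi$ *explains* the crossing if $\Phi(a,\cdot)=\varphi$ and $\Phi(\cdot,a')=\psi$. Let $\mathrm{row}(\Phi)$ and $\mathrm{col}(\Phi)$ be the fractions of rows and of columns on which the restriction of $\Phi$ is listed.

**Claim 4.4.** Let $\eta\ge1/s$. Apart from a set of mass $3\eta\ell$, every crossing is explained by some $\Phi$ with $\mathrm{row}(\Phi)\ge\eta$.

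*Proof.* We first show that from any set $\mathcal X$ of crossings of mass at least $\eta$, a single $\Phi$ explains mass at least $s^{-3s-6}/2$.

Select a random function from each nonempty list. For some outcome, the set $E$ of grid points at which the two selected functions form a crossing in $\mathcal X$ has density at least $\eta/\ell^2\ge s^{-3}$. Now sample rows $a_0,\dots,a_s,a$ and a column $a'$. By convexity, $a'$ meets all $s+2$ rows in $E$ with probability at least $s^{-3s-6}$. At a cost of $3/q$ in this probability, we may also require that:

- the rows $a_0,\dots,a_s$ are affinely independent; and
- more than a $1/q$ fraction of the columns meet all $s+2$ rows in $E$.

Let $\Phi$ interpolate the selected functions on $a_0,\dots,a_s$. On any column that meets these rows in $E$, the selected function is the restriction of $\Phi$. The selected function on row $a$ thus agrees with $\Phi(a,\cdot)$ on more than a $1/q$ fraction of the row, and so equals it. Hence $\Phi$ explains the crossing at $(a,a')$. Fixing the best $a_0,\dots,a_s$ proves the assertion.

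The total mass is at most $\ell^2$. Applying the assertion repeatedly, we find distinct $\Phi_1,\dots,\Phi_M$ that explain all but mass $\eta$, where $M\le2s^{3s+8}\le\sqrt q$. Two of them have the same restriction on at most a $1/q$ fraction of the columns, so
$$\sum_t\mathrm{col}(\Phi_t)\le\ell+M^2/q\le\ell+1 .$$
Each $\Phi_t$ explains mass at most $\mathrm{row}(\Phi_t)\,\mathrm{col}(\Phi_t)$. Those with $\mathrm{row}(\Phi_t)<\eta$ therefore explain mass at most $\eta(\ell+1)$. ∎

The second claim is a low degree test in the 99% regime. It combines the self-correction argument of Rubinfeld and Sudan [RS96] with iterative correction on an expander, as in [DELLM22].

**Claim 4.5.** Let $u=t+2\le q$ and suppose that $\xi,\lambda\le1/(20u^3)$. Suppose that for every $j$, the function $h\colon V\to\mathbb F$ is $\xi$-close to a function of degree at most $t$ on each $j$-flat. Then $h$ is $4u\xi$-close to a member of $\mathcal P_t$.

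*Proof.* A *probe* $\pi$ consists of a random $j$, a random nonzero $a\in A_j$, and random distinct $\tau_1,\dots,\tau_{t+1}\in\mathbb F^*$. Let $T_\pi h(x)$ be the value at $x$ obtained by Lagrange interpolation from the points $x+\tau_ia$. The operators $T_\pi$ are linear combinations of translations, so they commute. Define
$$B_\pi=\{x:h(x)\ne T_\pi h(x)\},\qquad w(x)=\Pr_\pi[x\in B_\pi],\qquad v=\mathbb E_xw(x).$$
Initially $v\le u\xi$.

The $u$ points $x,x+\tau_1a,\dots,x+\tau_{t+1}a$ are exchangeable, and the event $x\in B_\pi$ depends only on the set that they form. Therefore a change of $h$ at one point $x$ that lowers $w(x)$ by $d$ lowers $v$ by $ud/|V|$.

We show that while $v>0$, some change achieves $d\ge1/(4u)$. The process then reaches $v=0$, which means $h\in\mathcal P_t$, within $4u\xi|V|$ changes. In particular, at every stage and for every $\pi$ we have $\mu(B_\pi)\le5u^2\xi$.

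Let $\pi'$ be an independent probe and suppose that $x\in B_\pi$. If none of the points $x+\tau_i'a'$ is in $B_\pi$, then $(I-T_{\pi'})(I-T_\pi)h(x)\ne0$. By commutativity, one of the $u$ points of $(x,\pi)$ is then in $B_{\pi'}$. Fact 2.1 and exchangeability give
$$v\le u(5u^2\xi+\lambda)\,v+u\,\mathbb Ew^2,\qquad\text{so}\qquad\mathbb Ew^2\ge\frac v{2u}.$$

Next let $z(x)=\Pr_{\pi,\pi'}[T_\pi h(x)\ne T_{\pi'}h(x)]$. If no $x+\tau_ia$ is in $B_{\pi'}$ and no $x+\tau'_ia'$ is in $B_\pi$, then both values equal $T_\pi T_{\pi'}h(x)$. Thus $z(x)\le2u\,\mathbb E_{j,a}w(x+a)$, and Fact 2.1 gives
$$\mathbb E[wz]\le2u\big(v^2+\lambda\,\mathbb Ew^2\big)\le2u(2uv+\lambda)\,\mathbb Ew^2\le\tfrac12\mathbb Ew^2 .$$
Hence $\mathbb E[w(w-z)]\ge v/(4u)$, and some $x$ has $w(x)-z(x)\ge1/(4u)$. Replacing $h(x)$ by the most likely value of $T_\pi h(x)$ makes $w(x)$ at most $z(x)$. ∎

### 4.3 Proof of Lemma 4.2: From Agreement to List Agreement

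The bound on the list sizes is Claim 2.2, so it remains to prove consistency.

#### 4.3.1 Localizing to a square

A *random square* is the map $(a,a')\mapsto z+a+a'$ on $A_i\times A_j$, for independent uniform $i,j\in\mathbb Z_m$ and $z\in V$. We do not need this map to be injective. Its rows are $j$-flats and its columns are $i$-flats. We pull $\Lambda$ back to the grid, and for a bi-affine $\Phi$ we put
$$\mathrm{Var}(\Phi)=\mathbb E_{a'}\big(\mathrm{agr}(\Phi(\cdot,a'))-\mathrm{agr}(\Phi)\big)^2 .$$

**Claim 4.6.** Over a random square, $\mathbb E\big[\max_\Phi\mathrm{Var}(\Phi)\big]\le4L\lambda^{1/6}$.

*Proof.* Let $\alpha=\lambda^{1/6}$, and let $\mathcal H(W)$ be the set of affine functions on $W$ with agreement at least $\alpha$. By Claim 2.2 it has size at most $\ell_0=2L/\alpha^2$. Write $r_\varphi(x)=\mathbf 1[\varphi(x)\in\Lambda(x)]-\mathrm{agr}(\varphi)$. Fix $j$, and for $d\in A_j$ define
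$$K_d(x)=\sum_{\varphi\in\mathcal H(x+A_j)}r_\varphi(x)\,r_\varphi(x+d),\qquad \bar K(d)=\mathbb E_xK_d(x).$$

The function $\bar K$ on $A_j$ is an average of sums of autocorrelations of mean-zero functions. Its Fourier coefficients are therefore nonnegative, vanish at the trivial character, and sum to $\bar K(0)\le\ell_0$.

Multiplication by $\omega$ preserves $\Lambda$ and permutes the $j$-flats, so $\bar K(\omega d)=\bar K(d)$. Every nontrivial character of $A_j$ has an orbit of size $r\ge p$ under $\omega$. So each coefficient is at most $\ell_0/p$, and by Parseval $\mathbb E_d\bar K(d)^2\le\ell_0^2/p\le\lambda\ell_0^2$.

Apply Fact 2.1 to $K_d$ and average over $d$. For a random $j$-flat $W$, a random $i$ and a random $a\in A_i$, we obtain
$$\mathbb E\sum_{\substack{\varphi\in\mathcal H(W)\\ \tilde\varphi\in\mathcal H(W+a)}}\Big(\mathbb E_{x\in W}\,r_\varphi(x)\,r_{\tilde\varphi}(x+a)\Big)^2=\mathbb E\big[K_d(x)K_d(x+a)\big]\le2\lambda\ell_0^2.\tag{2}$$

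For any square and any $\Phi$ we have $\mathrm{Var}(\Phi)=\mathbb E_{a,\tilde a}\langle r_{\Phi(a,\cdot)},r_{\Phi(\tilde a,\cdot)}\rangle$. If one of the two rows has agreement less than $\alpha$, the inner product is at most $\alpha$. Otherwise, it is at most the square root of the sum in (2) for these two rows. Neither bound depends on $\Phi$, so the expected maximum is at most $\alpha+\ell_0\sqrt{2\lambda}\le4L\lambda^{1/6}$. ∎

#### 4.3.2 Choosing the threshold

Given $\theta$, define
$$R_j(x)=\{\varphi(x):\varphi\in\mathcal L(x+A_j)\},\qquad D(x,b)=\{j\in\mathbb Z_m:b\in R_j(x)\}.$$
Invariance of $\Lambda$ gives $R_{j+1}(\zeta x)=R_j(x)$, and so $D(\zeta x,b)=D(x,b)+1$. For $D,D'\subseteq\mathbb Z_m$, let $\Delta(D,D')$ be the density of their symmetric difference. Put $\kappa=L^5\lambda^{1/36}$.

**Claim 4.7.** For some $\theta\in[\frac1{2L},\frac1L]$,
$$\mathbb E_W\sum_{\varphi\in\mathcal L(W)}\mathbb E_{x,x'\in W}\,\Delta\big(D(x,\varphi(x)),D(x',\varphi(x'))\big)\le\kappa .$$

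*Proof.* By symmetry, the left side is twice the expected number of $\varphi\in\mathcal L(W)$ with $\varphi(x)\in R_i(x)$ and $\varphi(x')\notin R_i(x')$, for a random $i$. Realize $W$ as a random row of a random square, with $x$ and $x'$ in independent columns $a'$ and $a''$.

Each such $\varphi$ takes part in a crossing at $x$. Apply Claim 4.4 with $\eta=\lambda^{1/36}$. Apart from an expected $3\eta\ell$ functions $\varphi$, this crossing is explained by a member of
$$\mathcal F=\{\Phi:\mathrm{agr}(\Phi)\ge\eta/(2L)\}.$$
The family $\mathcal F$ does not depend on $\theta$, and $|\mathcal F|\le8L^3/\eta^2$ by Claim 2.2.

The explaining $\Phi$ determines $\varphi$. Its column $a'$ is listed. Its column $a''$ is not, since it takes the value $\varphi(x')$ at $x'$. So $\theta$ lies between the agreements of these two columns. For a fixed $\Phi$, and for uniform $\theta,a',a''$, this has probability at most $2L\sqrt{2\,\mathrm{Var}(\Phi)}$.

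By Claim 4.6, the average over $\theta$ of the left side is therefore $O(\eta\ell+L^{4.5}\eta^{-2}\lambda^{1/12})\le\kappa$. ∎

We fix this $\theta$.

#### 4.3.3 Spreading to all directions

**Claim 4.8.** Let $D,D'\subseteq\mathbb Z_m$ with $\rho\le\mu(D)\le1-\rho$. For every $t>0$,
$$\Pr_{g\in\mathbb Z_m}[\Delta(D+g,D')\le t]\le1/p+6t/\rho .$$

*Proof.* The probability is at most the density $\beta$ of the symmetric set $H=\{g:\Delta(D+g,D)\le2t\}$. Suppose that $\beta>1/p$. Since $m$ is a power of $p$, the set $H$ generates $\mathbb Z_m$.

The Cayley graph of $H$ has diameter at most $3/\beta$, because every third vertex of a shortest path has its own disjoint translate of $H$. Hence $\Delta(D+g,D)\le6t/\beta$ for all $g$. The average of this distance over $g$ is $2\mu(D)(1-\mu(D))\ge\rho$, so $\beta\le6t/\rho$. ∎

Let $\delta(x,b)=\mu(D(x,b))$. This function is invariant, and $\sum_b\delta(x,b)\le\ell$ for every $x$. For $S\subseteq V\times\mathbb F$ put
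$$\nu(S)=\mathbb E_x\sum_{b\in S(x)}\delta(x,b)=\mathbb E_{j,x}|S(x)\cap R_j(x)| .$$
Set $\rho=\kappa^{1/8}$ and $\tau=\kappa^{1/2}$.

**Claim 4.9.** The quantity $\nu(\{\delta\le1-2\rho\})$ is negligible.

*Proof.* Sample $j$, $x$ and $x'\in x+A_j$. For each $b\in R_j(x)$, fix a function $\varphi_b\in\mathcal L(x+A_j)$ with $\varphi_b(x)=b$, chosen without reference to $x'$.

**The middle range:** Let $B=\{\rho\le\delta\le1-\rho\}$ and $B'=\{2\rho\le\delta\le1-2\rho\}$. The kernel $\exp(-\Delta(D,D')/\tau)$ is a product over $\mathbb Z_m$ of positive semidefinite kernels. So it equals $\langle \mathbf e_D,\mathbf e_{D'}\rangle$ for some unit vectors $\mathbf e_D$. Define
$$w(x)=\sum_{b\in B(x)}\mathbf e_{D(x,b)},$$
which is a sum of at most $\ell/\rho$ terms.

Multiplying $x$ by a random element of $G$ shifts $D(x,b)$ uniformly. Integrating Claim 4.8 gives $\mathbb E_g\langle \mathbf e_{D+g},\mathbf e_{D'}\rangle\le1/p+6\tau/\rho$. This bounds $\|\mathbb Ew\|^2$, and Fact 2.1 yields
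$$\mathbb E\langle w(x),w(x')\rangle\le(\ell/\rho)^2(2\lambda+6\tau/\rho)=O(\ell^2\rho).$$

On the other hand, all terms of this inner product are nonnegative. Consider $b\in B'(x)\cap R_j(x)$. If $D(x,b)$ and $D(x',\varphi_b(x'))$ are within distance $\tau$, then $\varphi_b(x')\in B(x')$, and $b$ contributes at least $\exp(-1)$. By Claim 4.7, the expected number of $b$ for which this fails is at most $\kappa/\tau$. Hence $\nu(B')\le\kappa/\tau+O(\ell^2\rho)$.

**The low range:** Consider $b\in R_j(x)$ with $\delta(x,b)<2\rho$. With probability at least $\theta$ we have $\varphi_b(x')\in\Lambda(x')$. When this happens, either the two direction sets are more than $\rho$ apart, or $\delta(x',\varphi_b(x'))<3\rho$. The expected number of pairs of listed functions that collide at $x'$ is at most $\ell^2/q$. Therefore
$$\theta\cdot\nu(\{\delta<2\rho\})\le\frac\kappa\rho+\nu(\Lambda\cap\{\delta<3\rho\})+\frac{\ell^2}q\le\frac\kappa\rho+3\rho L+\frac{\ell^2}q .$$
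Both ranges thus have negligible mass. ∎

#### 4.3.4 Consistency of the lists

Let $R=\{\delta>1-2\rho\}$. This set is invariant, and $|R(x)|\le2\ell$. We have $\mathbb E_{j,x}|R(x)\setminus R_j(x)|\le4\rho\ell$, while $\mathbb E_{j,x}|R_j(x)\setminus R(x)|$ is negligible by Claim 4.9.

So $\Pr_x[R_j(x)\ne R(x)]$ is negligible on average over $j$. By invariance it has the same value for every $j$. Finally, two listed functions collide at $x$ with probability at most $\ell^2/q$. This proves Lemma 4.2. ∎

### 4.4 Proof of Lemma 4.3: List Agreement Testing

#### 4.4.1 Correcting the symmetric functions

Two random points of a random flat satisfy $|R(x)|=|R(x')|$ with probability at least $1-2\xi$. Apply Fact 2.1 to the standard basis vector indexed by $|R(x)|$. It follows that for some $k$ we have $\Pr_x[|R(x)|=k]\ge1-2\xi-\lambda$, and consistency forces $k\le\ell$. If $k=0$ we are done, so assume that $k\ge1$.

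For $1\le t\le k$, let $h_t(x)$ be the $t$-th elementary symmetric function of $R(x)$. For every $j$, it is $\xi$-close to the $t$-th elementary symmetric function of the values $\varphi(x)$, $\varphi\in\mathcal L(x+A_j)$. The latter has degree at most $t$ on each $j$-flat. By Claim 4.5, $h_t$ is $O(\ell\xi)$-close to some $g_t\in\mathcal P_t$. Since $h_t$ is invariant, Claim 3.2 applied to $g_t(\zeta x)-g_t(x)$ shows that $g_t$ is invariant. Define
$$P(x,Y)=Y^k+\sum_{t=1}^k(-1)^tg_t(x)\,Y^{k-t}.$$

Call $x$ *$j$-good* if $\mathcal L(x+A_j)$ consists of $k$ functions whose values at $x$ are distinct and are the roots of $P(x,\cdot)$. For each $j$, all but an $O(\ell^2\xi+\lambda)$ fraction of the points are $j$-good.

Call a $j$-flat *split* if more than half of its points are $j$-good. For each $j$, all but an $O(\ell^2\xi+\lambda)$ fraction of the $j$-flats are split. On a split flat $W$,
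$$P(x,Y)=\prod_{\varphi\in\mathcal L(W)}(Y-\varphi(x))\qquad\text{for all }x\in W.\tag{3}$$
Indeed, each coefficient of the difference has degree at most $k$ on every line of $W$. If it were nonzero at one point, the lines through that point would show that it is nonzero on most of $W$.

#### 4.4.2 Passing to a cover

Let $\widetilde V=A_0\oplus\dots\oplus A_{m-1}$ be the external direct sum. Let $\sigma\colon\widetilde V\to V$ be the summation map, which is onto, and let $Z=\ker\sigma$. Choosing bases divides the coordinates of $\widetilde V$ into $m$ blocks of size $s$.

Let $\mathcal S$ be the ring of polynomials on $\widetilde V$ over $\mathbb F$ that are unchanged by translation by each $z\in Z$. It is closed under directional derivatives.

**Claim 4.10.** If $st<q$, then $h\mapsto h\circ\sigma$ identifies $\mathcal P_t$ with the polynomials in $\mathcal S$ that have degree at most $t$ in each block.

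*Proof.* Such a polynomial descends to a member of $\mathcal P_t$. Conversely, let $h\in\mathcal P_t$. Then $h\circ\sigma$ is given by a unique polynomial $\tilde h$ with individual degrees at most $t$, and uniqueness gives $\tilde h\in\mathcal S$.

For $a$ in block $j$, the polynomial $\tilde h(x+Ta)$ has degree at most $st<q$ in $T$. So for $d>t$, its coefficient of $T^d$ vanishes at all $(x,a)$. That coefficient has individual degrees below $q$, and is therefore the zero polynomial. Hence $\tilde h$ has degree at most $t$ in block $j$. ∎

In particular, members of $\mathcal P_1$ are affine on flats. From now on we regard $P$ as an element of $\mathcal S[Y]$. It has degree at most $k$ in $Y$ and any one block jointly.

The next step uses Hensel lifting, in the spirit of the low degree test of Arora and Sudan [AS03].

**Claim 4.11.** We have $P=\prod_{i=1}^k(Y-y_i)$, where each $y_i$ is a polynomial on $\widetilde V$ that is affine along every direction lying in a single block.

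*Proof.* Fix $j$ and a vector $a$ in block $j$. Let $P_Y$ and $P_a$ be the derivatives of $P$ in $Y$ and in the direction $a$. Define
$$Q(x,Y,T)=P_Y^{\,k}\cdot P\big(x+Ta,\;Y-TP_a/P_Y\big)\in\mathcal S[Y,T].$$
It has degree at most $2k^2$ in $Y$ and any one block jointly. Let $\overline Q$ be its remainder on division by the monic polynomial $P$. Division does not increase these degrees, so the coefficients of $\overline Q$ descend to members of $\mathcal P_{2k^2}$.

Suppose that $\sigma(x)$ is a $j$-good point of a split $j$-flat $W$, and let $\varphi\in\mathcal L(W)$. By (3), the polynomial $P(x+Ta,\varphi(\sigma x)+T\varphi'(a))$ vanishes for all $T\in\mathbb F$. Its degree is less than $q$, so it vanishes identically. Differentiating at $T=0$ gives $\varphi'(a)=-P_a/P_Y$ at the simple root $\varphi(\sigma x)$. Thus $Q(x,\varphi(\sigma x),T)=0$.

So $\overline Q(x,Y,T)$ has $k$ distinct roots in $Y$ and degree less than $k$, and it vanishes at this $x$. This covers more than half of the points of $V$. By Claims 3.2 and 4.10, $\overline Q=0$. In other words, $P$ divides $Q$.

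Now choose $x_0\in\widetilde V$ at which $P$ has $k$ distinct roots in $\mathbb F$. By Hensel's lemma, $P=\prod_i(Y-y_i)$ with power series $y_i\in\mathbb F[[x-x_0]]$, and each $P_Y(x,y_i)$ is a unit. Since $Q(x,y_i,T)=0$, the series
$$y_i(x)-T\cdot(P_a/P_Y)(x,y_i(x))$$
is a root of $P(x+Ta,Y)$ in $\mathbb F[[x-x_0,T]]$. It has the same constant term as the root $y_i(x+Ta)$, so the two are equal.

Hence $y_i(x+Ta)$ has degree at most $1$ in $T$. Taking $a$ to be each basis vector shows that $y_i$ is a multilinear polynomial, and general $a$ gives the claim. ∎

#### 4.4.3 Concluding the global structure

Define the linear map
$$\tilde\zeta(a_0,\dots,a_{m-1})=(\zeta a_{m-1},\zeta a_0,\dots,\zeta a_{m-2})$$
on $\widetilde V$. It permutes the blocks, and satisfies $\sigma\tilde\zeta=\zeta\sigma$ and $\tilde\zeta^m=\omega\cdot\mathrm{Id}$. Let $\Gamma$ be the group generated by $\tilde\zeta$ and the translations by $Z$.

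The group $\Gamma$ preserves $P$, because each $g_t$ is invariant. By unique factorization it permutes $y_1,\dots,y_k$. As $k<p$, every element of $\Gamma$ whose order is a power of $p$ fixes each $y_i$.

This applies to $\tilde\zeta$. It also applies to the map $x\mapsto\omega x+z$ for every $z\in Z$, which has order $r$ because $\omega\ne1$. Composing with $x\mapsto\omega^{-1}x$, we see that translation by $z$ fixes each $y_i$.

So each $y_i$ descends to an invariant member of $\mathcal P_1$, that is, to a member of $\mathcal A$. On a split flat, (3) and unique factorization show that $\mathcal L(W)$ consists exactly of the $k$ functions $y_i|_W$. This proves Lemma 4.3, and with it Theorem 4.1. ∎

## 5 Proof of Theorem 1.2

In this section words take values in $\{\pm1\}$, so that $\langle f,c\rangle=1-2\,\mathrm{dist}(f,c)$. We extend $f$ to $V\times\mathbb F$ by setting $f(x,e)=0$ when $x=0$ or $e=0$. The *local view* of $f$ at a flat $W=w+A_j$ is the function on $\mathbb F\oplus A_j$ given by $f_W(e,v)=f(w+v/e,e)$, with $f_W(0,v)=0$. We index its Fourier coefficients by affine functions on $W$, using (1).

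**Theorem 5.1.** Let $L\ge4/\varepsilon^2$. For every word $f$ there are $y_1,\dots,y_k\in\mathcal A$, with $k\le8L^3$, such that for all but an $\varepsilon$ fraction of flats $W$:

1. $|\widehat{f_W}(y_i|_W)-\langle f,c_{y_i}\rangle|\le\varepsilon$ for every $i$.
2. Every other Fourier coefficient of $f_W$ has absolute value less than $\varepsilon$.

*Proof.* Let $g(x,b)=\mathbb E_{e\in\mathbb F}f(x,e)(-1)^{\mathrm{Tr}(eb)}$. Then
$$\widehat{f_W}(\varphi)=\mathbb E_{x\in W}\,g(x,\varphi(x)),\qquad \mathbb E_{x\in V}\,g(x,y(x))=(1-q^{-1})(1-q^{-m})\langle f,c_y\rangle .$$
The set $\Lambda=\{(x,b):|g(x,b)|\ge\varepsilon/2\}$ is invariant, and $|\Lambda(x)|\le4/\varepsilon^2\le L$ by Parseval. If $|\widehat{f_W}(\varphi)|\ge\varepsilon$, then $\mathrm{agr}(\varphi)\ge\varepsilon/2\ge1/L$. So Theorem 4.1 gives the second item for all but a negligible fraction of flats.

By Fact 2.1, each $\widehat{f_W}(y_i|_W)$ has variance at most $\lambda$ over $W$. Chebyshev's inequality and a union bound give the first item, again with negligible exceptions. ∎

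### 5.1 Deriving Theorem 1.2 from Theorem 5.1

We may assume that $\varepsilon$ is small, and we take $L=\lceil4/\varepsilon^2\rceil$. We prove soundness with $8\varepsilon$ in place of $\varepsilon$, which suffices.

**Distance, length and construction:** If $y(x)\ne0$, then $\mathrm{Tr}(e\,y(x))=1$ for exactly $q/2$ values of $e\in\mathbb F^*$. By Claim 3.2, every nonzero $y\in\mathcal A$ therefore gives a word of weight $1/2\pm O(\lambda)$. In particular, $y\mapsto c_y$ is injective.

By Lemma 3.3 we have $n\ge2^{\gamma m/2}$ for large $m$. The length is at most $q^{m+1}\le n^{O(s^6)}=n^{\mathrm{poly}(1/\varepsilon)}$. Exhaustive search finds $A$, and Gaussian elimination finds a basis of $\mathcal A$, in time $q^{O(sm)}$. This is polynomial in $n$.

**Soundness at large distance:** Let $\delta=\mathrm{dist}(f,\mathcal C)$. The constant functions lie in $\mathcal A$, and their codewords average to zero at every coordinate, so $\delta\le1/2$. On a flat satisfying Theorem 5.1, the computation of [BCHKS96] gives
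$$\mathbb E_{u,u'}f_W(u)f_W(u')f_W(u+u')=\sum_\varphi\widehat{f_W}(\varphi)^3\le1-2\delta+\varepsilon .$$
The conditioning in the tester changes this expectation by at most $3/q$. Accounting for the exceptional flats and the singleton cells, we get $1-2\,\mathrm{rej}(f)\le1-2\delta+3\varepsilon$. So $\mathrm{rej}(f)\ge\delta-2\varepsilon$, which is at least $(1-8\varepsilon)\delta$ when $\delta\ge1/4$.

**Soundness at small distance:** Suppose that $\delta\le1/4$, and let $E$ be the set where $f$ differs from a nearest codeword. Each query is in $E$ with probability $\delta$. We bound the probability that two given queries are both in $E$.

On a uniformly random flat, two queries form a step of the product of two walks: the walk of Section 3.1, and the walk on the complete graph on $\mathbb F^*$. Its nontrivial eigenvalues are at most $\lambda$. So the cells that are flats contribute at most $(1+o(1))\,\delta(\delta+\lambda)$.

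A nonzero $x$ lies in at most $s$ of the subspaces $A_j$, because the vectors $\zeta^{-j}x$, $0\le j<m$, are linearly independent. So the singleton cells contribute at most $\delta s/m$.

The tester rejects when exactly one query is in $E$. By inclusion–exclusion,
$$\mathrm{rej}(f)\ge3\delta-6\delta\big(\delta+\lambda+o(1)\big)\ge\delta .\qquad∎$$

### 5.2 Proof of Corollary 1.3

Use the code above with $\varepsilon'=\varepsilon/(4t^2)$ in place of $\varepsilon$. Sample a cell and vectors $u_1,\dots,u_t\in U$, conditioned on all $u_a$ and all $u_a+u_b$ with $a<b$ having nonzero first coordinates. Run the $\binom t2$ parity checks on the triples $(u_a,u_b,u_a+u_b)$. Codewords always pass.

We follow the analysis of Håstad and Wigderson [HW03]. Up to an error $t^2/q$, the acceptance probability on a flat $W$ is
$$\mathbb E\prod_{a<b}\tfrac12\big(1+f_W(u_a)f_W(u_b)f_W(u_a+u_b)\big),$$
where the $u_a$ are now unconditioned. Expand the product. The empty term is $2^{-\binom t2}$.

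In any other term, choose a pair $(a,b)$ that occurs and fix all the other vectors. What remains has the form $\mathbb E[f_W(u_a+u_b)\,g(u_a)\,g'(u_b)]$ with $|g|,|g'|\le1$. This is at most $\max_\varphi|\widehat{f_W}(\varphi)|$ in absolute value. By Theorem 5.1, that maximum is at most $\max_c|\langle f,c\rangle|+\varepsilon'$ for all but an $\varepsilon'$ fraction of flats. Averaging over the cell finishes the proof. ∎
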